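\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{prop}[Thm]{Proposition}
\newtheorem{lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{exmp}[Thm]{Example}
\newtheorem{rem}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rev}{\mathrm{rev}}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title[Generalized property F in dimensions at least four]{Generalized property F for topological field theories in dimensions at least four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every indecomposable unitary topological quantum field theory of dimension $d\geq4$ has generalized property F: the mapping class group of each closed $(d-1)$-manifold acts on its state space with finite projective image. Only Atiyah's axioms are assumed. Infinite projective images are therefore special to dimension three. In even dimension $2q$ we also determine the partition functions, without assuming unitarity or semisimplicity. A theory whose state space on the sphere is one-dimensional has the partition function of a finite higher gauge theory if and only if its value on $S^q\times S^q$ is nonzero.
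\end{abstract}
\maketitle

\section{Introduction}

A braided fusion category has property F when all its braid group representations have finite image. Naidu and Rowell \cite{NR} conjectured that this happens exactly for weakly integral categories. Green and Nikshych \cite{GN} settled the weakly group-theoretical case, and the necessity of weak integrality for modular categories was recently established in \cite{ABCPT,LR2}. Building on Gustafson's theorem for Dijkgraaf--Witten theories \cite{Gu}, Li and Ruan \cite{LR1} showed that weakly group-theoretical modular categories satisfy the analogous condition on all surfaces, which they call \emph{generalized property F}. Some hypothesis on the category is unavoidable, since the unitary $SU(2)$ theories have infinite image at almost all levels \cite{Fu}.

The same question can be asked of a topological quantum field theory (TQFT) of any dimension $d$. Above dimension three one expects finiteness to hold in general, because the known classifications of topological orders produce only theories of gauge type \cite{LKW,LW,JF,JFY}. Those classifications begin with a higher fusion category of extended operators, which is not part of Atiyah's axioms \cite{At}. Within Atiyah's axioms, the closest results are due to Reutter \cite{Re} and to Reutter and Schommer-Pries \cite{RSP}. They show that semisimple theories of even dimension depend only on stable diffeomorphism classes, and that finite gauge theories detect these classes under a finiteness condition. This leaves open what the theories are, and whether their mapping class group representations are finite.

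We show that every indecomposable unitary TQFT of dimension $d\geq4$ has generalized property F (Theorem~\ref{thm:main}). Unless $d\in\{8,12,16,\dots\}$, the linear image is finite and indecomposability can be dropped. In even dimensions, finiteness comes from a structure theorem (Theorem~\ref{thm:even}). Let $Z$ be any TQFT of dimension $2q\geq4$ whose state space on the sphere is one-dimensional, and suppose that $Z(S^q\times S^q)\neq0$. Then there are a fibration $B\to BSO$ whose fiber has finite homotopy groups, a character $\alpha$ of the bordism group $\Omega_{2q}(B)$, and $\lambda\in\C^\times$, such that
\[
Z(M)=\lambda^{\chi(M)}\sum_{g\in\pi_0\Map(M,B)}m(g)\,\alpha(M,g)
\]
for all closed $M$. Here $m(g)$ is the homotopy cardinality of the component of $g$. This is the partition function of a generalized Dijkgraaf--Witten theory \cite{DW,Qu,FHLT,RSP}. The hypothesis on $S^q\times S^q$ is also necessary, and it holds for unitary and for semisimple theories. The proofs rest on two constructions.

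First, we recover the gauge field $B$ from $Z$, in any dimension. If $N$ is a handlebody with handles of index less than $q=\lfloor d/2\rfloor$, then the state space of $\partial N$ is a commutative algebra that depends only on the homotopy type of $N$ over $BSO$. Each character of this algebra defines finite quotients of the homotopy groups of $N$ over $BSO$, and their orders are uniformly bounded. A character with the largest possible quotients produces $B$, and every one of these algebras turns out to be the algebra of functions on $\pi_0\Map(N,B)$ (Theorem~\ref{thm:functions}). This computes the effect on $Z$ of all surgeries when $d$ is even, and of all surgeries except those on $q$-spheres when $d=2q+1$.

Second, we treat the remaining surgeries in odd dimensions. After a gauge-fixing step, the operators supported on a $q$-sphere form the group algebra of a finite abelian group, and crossing changes act through bicharacters (Lemma~\ref{lem:group}). Surgery on a link is then a Gauss sum of elements of one finite group, so it takes only finitely many values up to positive scalars (Proposition~\ref{prop:middle}). Bordism theory shows that a finite-index subgroup of the mapping class group acts by such surgeries.

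Several ideas are borrowed. The use of the algebras attached to products of spheres, and of the surgery elements in them, comes from \cite{Re,RSP}. Choosing a maximal idempotent is modelled on the characterization of graph homomorphism functions in \cite{FLS}, and the role of exponential growth recalls Deligne's theorem \cite{De}. Like \cite{LR1}, we split state spaces into gauge sectors and study one sector at a time. Our odd-dimensional argument uses unitarity, and it does not classify odd-dimensional theories.

Section~\ref{sec:prelim} collects the background on TQFTs, bordism and handlebodies. Section~\ref{sec:decomp} constructs $B$ and the decomposition of state spaces. Sections~\ref{sec:even} and~\ref{sec:odd} deal with even and odd dimensions respectively, and Section~\ref{sec:F} proves the main theorem.

\subsection*{Notation and conventions}
Manifolds are smooth, compact and oriented. Embeddings of codimension zero preserve orientation. We fix $d\geq4$ and put $q=\lfloor d/2\rfloor$.
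\begin{center}
\begin{tabular}{ll}
\hline
Notation & Meaning\\
\hline
$V(Y)$ & State space of a closed $(d-1)$-manifold $Y$\\
$Z(M)$, $Z(M;a)$ & Value of a $d$-manifold, and its value with $a$ inserted\\
$C^\rev$ & The bordism $C$ read backwards, with the opposite orientation\\
$\Mod(Y)$, $M_f$ & Oriented mapping class group, and mapping torus of $f$\\
$F(K)$ & Homotopy fiber of $K\to BSO$\\
$\Map(K,K')$ & Space of maps over $BSO$\\
$T_j$ & $S^j\times D^{d-j}$, with $T_{-1}=\varnothing$\\
$\#$, $\natural$ & Connected sum and boundary connected sum\\
\hline
\end{tabular}
\end{center}

\section{Preliminaries}\label{sec:prelim}

\subsection{Topological field theories}
A $d$-dimensional \emph{TQFT} is a symmetric monoidal functor $Z$ from the oriented bordism category to complex vector spaces. The spaces $V(Y)$ are finite-dimensional, $\Mod(Y)$ acts on $V(Y)$ through mapping cylinders, and $\Tr Z(f)=Z(M_f)$. The theory is \emph{unitary} if the $V(Y)$ are Hilbert spaces, compatibly with tensor products, and $Z(C^\rev)=Z(C)^\dagger$ for every bordism $C$.

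We call $Z$ \emph{simple} if $\dim V(S^{d-1})=1$. In that case $Z(S^d)\neq0$, because $Z(D^d)$ is the unit of the algebra $V(S^{d-1})$ and the pairing on this line is perfect. A unitary theory is a finite direct sum of simple unitary theories \cite{Sa}, so for unitary theories simple means indecomposable.

Given an embedding $N\subset\operatorname{int}M$ of $d$-manifolds and a vector $a\in V(\partial N)$, we write $Z(M;a)\in V(\partial M)$ for the image of $a$ under the bordism $M\setminus\operatorname{int}N$. We call this the \emph{insertion} of $a$. It depends only on the isotopy class of the embedding, and inserting $Z(N)$ gives $Z(M)$.

\begin{lem}\label{lem:growth}
For every closed connected $(d-1)$-manifold $P$ there is a number $\rho$ such that $\dim V(Y\#nP)=O(\rho^n)$ for every closed connected $Y$.
\end{lem}
\begin{proof}
The dimension equals $Z((Y\#nP)\times S^1)$. This is a matrix coefficient of the $n$-th power of the operator on $V(S^{d-2}\times S^1)$ defined by $(P\setminus\text{two discs})\times S^1$.
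\end{proof}

\subsection{Spaces over $BSO$}
A manifold is a space over $BSO$ through its stable tangent bundle. A map over $BSO$ is a map together with a homotopy between the two structure maps, and all maps below are of this kind. The fiber $F(K)$ is connected when $K$ is. We regard a sphere as lying over the base point of $BSO$, so that a map $S^j\to K$ is an ordinary map $S^j\to F(K)$. Cells are attached along such maps. If $K'=K\cup_\varphi e^k$, the homotopy fiber of $\Map(K',B)\to\Map(K,B)$ over $g$ is the space of null-homotopies of $g\varphi$ in $F(B)$. It is either empty or equivalent to the loop space $\Omega^kF(B)$.

For a space $X$ with finitely many nonzero homotopy groups, all finite, and $x\in\pi_0X$, put $m(x)=\prod_{i\geq1}|\pi_i(X,x)|^{(-1)^i}$. If $X\to X'$ is a fibration of such spaces with fiber $X_b$ over $b$, the long exact sequence gives
\begin{equation}\label{eq:fibration}
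\sum_{x\mapsto b}m(x)\psi(x)=m(b)\sum_{\gamma\in\pi_0X_b}m(\gamma)\psi(\gamma)
\end{equation}
for every function $\psi$ on $\pi_0X$.

A \emph{finite background} is a space $B$ over $BSO$ such that $F=F(B)$ is connected, $\pi_iF$ is finite for $i<q$, and $\pi_iF=0$ for $i\geq q$. We put
\[
\omega_k=\prod_{i\geq0}|\pi_{k+i}F|^{(-1)^i},\qquad\text{so that}\qquad\omega_k\omega_{k+1}=|\pi_kF|,\quad\omega_q=1.
\]
A \emph{$B$-structure} on a manifold $M$ is a point of $\Map(M,B)$. By induction over cells, this space has finitely many components and finite homotopy groups. If $N\to M$ is $(q-1)$-connected, then $M$ arises from $N$ by attaching cells of dimension at least $q$. Hence $\Map(M,B)\to\Map(N,B)$ is equivalent to an inclusion of components, and in particular it preserves the weights $m$.

The space $B$ has finite type, and $B\to BSO$ is a rational homology isomorphism. By the Pontryagin--Thom theorem, the bordism group $\Omega_d(B)$ is finitely generated and
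\begin{equation}\label{eq:bordism}
\Omega_d(B)\longrightarrow\Omega_d^{SO}\quad\text{has finite kernel}.
\end{equation}
In particular $\Omega_d(B)$ is finite unless $4$ divides $d$.

\subsection{Thin manifolds and surgery}
A $d$-manifold is \emph{thin} if it has a handle decomposition with all indices at most $q-1$. A \emph{skeleton} of $M$ is a $(q-1)$-connected embedding of a thin manifold in $M$. Every $M$ has a skeleton, and every map from a thin manifold to $M$ factors through it up to homotopy.

\begin{lem}\label{lem:embed}
Let $N$ be thin.
\begin{enumerate}
\item Isotopy classes of embeddings $N\to\operatorname{int}M$ correspond bijectively to $\pi_0\Map(N,M)$.
\item For $k\leq q$, every map $S^{k-1}\to F(N)$ is homotopic to the attaching map of a $k$-handle. Finitely many such handles can be attached disjointly.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Since $N$ has no handle of top index, regular homotopy classes of immersions correspond to homotopy classes of bundle maps $TN\to TM$ \cite{Hir,Ph}. The spine of $N$ has dimension at most $q-1$, so we may stabilize the bundles. As $2(q-1)+1<d$, a generic immersion is an embedding near the spine, and a generic regular homotopy is an isotopy near the spine.

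(2) The inclusion $\partial N\to N$ is $q$-connected and $2(k-1)<d-1$. The claim is therefore surgery below the middle dimension in $\partial N$ \cite[Ch.~1]{W1}.
\end{proof}

We identify $T_j$ with $S^j$ over $BSO$ by means of the standard embedding $T_j\subset D^d$. When $N'$ is obtained from $N$ by attaching a $k$-handle, we write $C:\partial N\to\partial N'$ for the resulting bordism, and $\varphi:T_{k-1}\to N$ for the attaching region pushed into the collar. The composite $C^\rev\circ C$ is the collar surgered along $\varphi$. Thus, for $N\subset M$, the manifold
\begin{equation}\label{eq:surgery}
M'=(M\setminus\operatorname{int}N)\cup C^\rev\cup N'
\end{equation}
is the result of surgery on $\varphi$. We call this a surgery of \emph{index} $k$. Its trace is equivalent to $M\cup_\varphi e^k$, and the inclusion of $M'$ in the trace is $(d-k)$-connected. The inverse surgery has index $d+1-k$.

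\section{Canonical decomposition of state spaces}\label{sec:decomp}

In this section $Z$ is a simple TQFT such that
\begin{equation}\label{eq:hyp}
Z(S^q\times S^{d-q})\neq0.
\end{equation}

\subsection{The algebras of thin manifolds}
For thin $N$, put $A(N)=V(\partial N)$. By Lemma~\ref{lem:embed}, every map $N\to M$ defines an insertion, which depends only on its homotopy class. In particular, a map $g:N\to L$ of thin manifolds induces a linear map $g_*:A(N)\to A(L)$, functorially in $g$. Disjoint union is the coproduct of spaces over $BSO$, and $A$ sends it to the tensor product. The fold map $N\sqcup N\to N$ therefore makes $A(N)$ a commutative algebra with unit $Z(N)$, and each $g_*$ is a homomorphism. If a thin manifold is embedded in the collar of $N$ by a map $g$, then inserting $a$ in the collar acts on $A(N)$ as multiplication by $g_*a$.

Let $\tr_N:A(N)\to\C$ be the value of $Z$ on $N^\rev$.

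\begin{lem}\label{lem:frob}
The form $(a,b)\mapsto\tr_N(ab)$ is nondegenerate.
\end{lem}
\begin{proof}
Let $\overline N$ be the second half of the double $DN$. The perfect pairing of $a\in A(N)$ with $b\in A(\overline N)$ is the insertion of $a\otimes b$ in $DN$. Since $N\to DN$ is $q$-connected, the inclusion of $\overline N$ is homotopic to a map $g$ into $N$. The pairing is therefore $\tr_N(a\cdot g_*b)$.
\end{proof}

For $-1\leq j\leq q$, the standard embedding gives a map $\ep:V(\partial T_j)\to V(S^{d-1})=\C$. Define
\[
s_j=Z(D^{j+1}\times S^{d-j-1})\in V(\partial T_j),\qquad
c_j=\ep(s_j)=\frac{Z(S^{j+1}\times S^{d-j-1})}{Z(S^d)}.
\]
Surgery on $T_j$ is the insertion of $s_j$. We have $c_{-1}c_0=1$, and \eqref{eq:hyp} says that $c_{q-1}\neq0$. A parallel copy of $T_j$ in $D^{j+1}\times S^{d-j-1}$ lies in a disc in the standard way. Hence
\begin{equation}\label{eq:s}
a\,s_j=\ep(a)s_j\qquad(a\in A(T_j),\ j\leq q-1).
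\end{equation}
If $c_j\neq0$, then $s_j/c_j$ is an idempotent on which $\ep$ takes the value $1$ and every other character vanishes.

The vector $s_j$ is never zero, since gluing it to $T_j$ gives $Z(S^d)$. So if $Z$ is unitary, then $c_j=\|s_j\|^2/Z(S^d)>0$ for all $j$. If $A(T_{q-1})$ is semisimple, then \eqref{eq:s} forces $c_{q-1}\neq0$. Thus \eqref{eq:hyp} holds for unitary theories and for the semisimple theories of \cite{Re,RSP}.

For a handle attachment $N\subset N'$, write $E=Z(C^\rev):V(\partial N')\to A(N)$.

\begin{lem}\label{lem:handle}
Let $N$ be thin and let $N'$ be obtained by attaching a $k$-handle along $\varphi$.
\begin{enumerate}
\item If $k\leq q$, then $E\circ Z(C)$ is multiplication by $\varphi_*s_{k-1}$. For several disjoint handles it is multiplication by the product of these elements.
\item Let $k\leq q-1$, let $g:N\to L$ be a map to a thin manifold, and let $L'$ be obtained by attaching a $k$-handle to $L$ along a map homotopic to $g\varphi$. There is a map $g':N'\to L'$ extending $g$ and carrying the new cell to the new cell, such that $g_*E=Eg'_*$.
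\item If $k\leq q-1$, then $E$ is $A(N)$-linear. If moreover $c_{k-1}\neq0$, every character $x$ of $A(N)$ with $x\varphi_*=\ep$ extends to $A(N')$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The bordism $C^\rev\circ C$ is the collar with $s_{k-1}$ inserted.

(2) Realize $g$ by an embedding, and let $P$ be $L$ surgered along $g\varphi$. By \eqref{eq:surgery}, $P$ contains $N'$ and $Z(P;a)=g_*E(a)$ for $a\in A(N')$. By Lemma~\ref{lem:embed}, $P$ is also the union of $L'$ and the reversed handle bordism of $L$. The trace of the surgery is equivalent to $L'$, and in it the embedding of $N'$ becomes a map $g'$ as described. Since $P$ is $q$-connected in the trace, this embedding is homotopic to $g'$ in $P$. Hence $Z(P;a)=E(g'_*a)$.

(3) Let $b\in A(N)$ and $a\in A(N')$. Both $E(ba)$ and $bE(a)$ are insertions of $b\otimes a$ in $N'\cup C^\rev$. The two maps from $N$ agree in the trace of the surgery, so they are homotopic. This proves linearity. The functional $xE$ vanishes on the ideal of $A(N')$ generated by $\ker x$, while $xE(1)=c_{k-1}\neq0$. So this ideal is proper, and $x$ extends.
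\end{proof}

\subsection{Reconstruction of the gauge field}
Let $L$ be connected and thin, let $1\leq j\leq q-1$, and suppose that $c_j\neq0$. Put $L'=L\natural T_j\simeq L\vee S^j$, and let $t\in\pi_jF(L')$ be the class of the new sphere. We write homotopy groups multiplicatively. For $a\in\pi_jF(L)$, let $r_a:L'\to L$ be the retraction that sends $t$ to $a$, and let
\[
p_a=(ta^{-1})_*(s_j/c_j)\in A(L').
\]

\begin{lem}\label{lem:cancel}
The map $r_{a*}$ restricts to an isomorphism $p_aA(L')\to A(L)$, and $E(p_ab)=c_j^{-1}r_{a*}(b)$ for all $b\in A(L')$.
\end{lem}
\begin{proof}
Represent $ta^{-1}$ by a framed sphere in $\partial L'$ that meets the belt sphere of the new handle once. Attach a $(j+1)$-handle along it, with bordism $C_2$. The two handles cancel. So the result is identified with $L$, we have $Z(C_2)=r_{a*}$, and $E\circ Z(C_2^\rev)$ is the identity. By Lemma~\ref{lem:handle}(1), $Z(C_2^\rev)r_{a*}(b)=c_jp_ab$. Applying $E$ gives the formula. The same identity shows that $r_{a*}$ is injective on $p_aA(L')$. It maps this ideal onto $A(L)$ because $r_a$ is a retraction and $r_{a*}(p_a)=1$.
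\end{proof}

For a character $u$ of $A(L)$, put
\[
R_j(u)=\{a\in\pi_jF(L):u\,a_*=\ep\},\qquad y_a=u\,r_{a*}.
\]

\begin{lem}\label{lem:saturate}
Suppose that $c_j\neq0$.
\begin{enumerate}
\item $R_j(u)$ is a normal subgroup, and $y_a=y_b$ if and only if $ba^{-1}\in R_j(u)$. The index $n_j(u)$ of $R_j(u)$ is bounded independently of $(L,u)$.
\item If $n_j(u)$ is as large as possible, then
\[
uE=c_j^{-1}\sum_{a\in\pi_jF(L)/R_j(u)}y_a,\qquad c_{j-1}c_j=n_j(u).
\]
\end{enumerate}
\end{lem}
\begin{proof}
(1) By Lemma~\ref{lem:cancel}, $y_a$ is the only character of $A(L')$ that extends $u$ and takes the value $1$ on $p_a$. Now $y_b(p_a)=1$ exactly when $ba^{-1}\in R_j(u)$. So this condition is an equivalence relation, and $R_j(u)$ is a subgroup. It is normal because $a_*$ depends only on the free homotopy class of $a$.

The retractions of $L\natural nT_j$ onto $L$ give $n_j(u)^n$ distinct characters of its algebra. Its boundary is $\partial L\#n(S^j\times S^{d-1-j})$, so Lemma~\ref{lem:growth} gives $n_j(u)\leq\rho$.

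(2) Let $y$ be any character of $A(L')$ extending $u$. The map
\[
\pi_jF(L)/R_j(u)\longrightarrow\pi_jF(L')/R_j(y)
\]
is injective, hence bijective by maximality. So $ta^{-1}\in R_j(y)$ for some $a\in\pi_jF(L)$. This means that $y(p_a)=1$, and thus $y=y_a$.

Let $1_u\in A(L)$ be the primitive idempotent belonging to $u$. By Lemma~\ref{lem:cancel}, the ring $p_a1_uA(L')$ is local, so $p_a1_u$ is the primitive idempotent belonging to $y_a$. Hence $1_u=\sum_ap_a1_u$ in $A(L')$, with one term for each coset. For $b\in A(L')$ we get
\[
uE(b)=uE(1_ub)=\sum_auE(p_a1_ub)=c_j^{-1}\sum_ay_a(b).
\]
Finally $E(1)=c_{j-1}$ by Lemma~\ref{lem:handle}(1), because the handle is attached trivially.
\end{proof}

Starting from $c_{q-1}\neq0$, the last identity shows by downward induction that $c_j\neq0$ for all $j\leq q-1$.

We can now construct $B$. For each $j$ with $1\leq j\leq q-1$, choose a pair $(L,u)$ with $n_j(u)$ maximal. Join these manifolds by $1$-handles, and extend the product character using Lemma~\ref{lem:handle}(3). Indices cannot decrease when a character is extended, so we obtain one pair $(L,u)$ for which every $n_j(u)$ is maximal.

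Next, for $j=1,\dots,q-2$ in turn, attach $(j+1)$-handles along generators of $R_j(u)$ and extend $u$. Finitely many handles suffice. Indeed $F(L)$ has finite type, so its fundamental group is finitely generated, and all its homotopy groups are finitely generated once the fundamental group is finite. After these steps $R_j(u)$ is trivial for $j\leq q-2$, and the indices are still maximal.

Let $B$ be obtained from $L$ by attaching $q$-cells along $R_{q-1}(u)$, and then higher cells that kill $\pi_iF(B)$ for $i\geq q$. Then $B$ is a finite background, and $F=F(B)$ satisfies
\begin{equation}\label{eq:pi}
\pi_jF=\pi_jF(L)/R_j(u),\qquad|\pi_jF|=c_{j-1}c_j\qquad(1\leq j\leq q-1).
\end{equation}

A map $g$ from a thin manifold $N$ to $B$ can be deformed into $L$. It then gives a character $u_g=u\,g_*$ of $A(N)$. This character depends only on the homotopy class of $g$ in $B$. To see this, let $g_0,g_1:N\to L$ be homotopic in $B$. They are homotopic in a manifold obtained from $L$ by attaching finitely many $q$-handles along elements $\varphi_i\in R_{q-1}(u)$, so $g_{0*}a$ and $g_{1*}a$ have the same insertion in that manifold. By Lemma~\ref{lem:handle}(1), their difference is annihilated by $\prod_i\varphi_{i*}s_{q-1}$, and $u$ does not vanish on this product.

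By construction, a map $\varphi:S^j\to F$ with $j\leq q-1$ is null-homotopic if and only if $u_\varphi=\ep$. Put
\[
b_k=\omega_{k+1}/c_k\quad(0\leq k\leq q-1),\qquad b_q=c_{q-1}.
\]
By \eqref{eq:pi} we have $b_kb_{k+1}=1$, so $b_k=b_0^{(-1)^k}$.

\begin{Thm}\label{thm:functions}
For every thin $N$, the characters $u_g$ identify $A(N)$ with the algebra of functions on $\pi_0\Map(N,B)$. Denote its minimal idempotents by $e_g$. If $N'$ is obtained by attaching a $k$-handle with $k\leq q-1$, and $g':N'\to B$ restricts to $g$, then
\begin{equation}\label{eq:weights}
E(e_{g'})=b_k\,\frac{m(g')}{m(g)}\,e_g.
\end{equation}
\end{Thm}
\begin{proof}
Fix $g:N\to B$, and let $\operatorname{Ext}(g)$ be the set of homotopy classes, relative to $N$, of extensions of $g$ to $N'$. We first show that
\begin{equation}\label{eq:ext}
u_gE=c_k^{-1}\sum_{\gamma\in\operatorname{Ext}(g)}u_\gamma.
\end{equation}
For $k=0$ this is the identity $c_{-1}=c_0^{-1}$. Let $k\geq1$, and let $\varphi$ be the attaching map. The idempotent $\varphi_*(s_{k-1}/c_{k-1})$ becomes $1$ in $A(N')$. If $g\varphi$ is essential in $F$, then $u_g$ vanishes on this idempotent, and both sides of \eqref{eq:ext} are zero by linearity of $E$.

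Otherwise, deform $g$ into $L$. Since $k-1\leq q-2$, the map $g\varphi$ is null-homotopic in $F(L)$. We may thus apply Lemma~\ref{lem:handle}(2) with $L'=L\natural T_k$, and obtain a map $\tilde g:N'\to L'$. Lemma~\ref{lem:saturate}(2) gives
\[
u_gE=uE\,\tilde g_*=c_k^{-1}\sum_{a\in\pi_kF}u\,(r_a\tilde g)_*.
\]
The set $\operatorname{Ext}(g)$ is a torsor under $\pi_kF$, and the maps $r_a\tilde g$ run through it once. This proves \eqref{eq:ext}.

Each component of $\Omega^kF$ has weight $\omega_{k+1}^{-1}$. So by \eqref{eq:fibration} we can rewrite \eqref{eq:ext} as
\begin{equation}\label{eq:ext2}
m(g)\,u_gE=b_k\sum_{g'\mapsto g}m(g')\,u_{g'},
\end{equation}
where $g'$ runs over $\pi_0\Map(N',B)$. Since $\tr_{N'}=\tr_N\circ E$, induction on the handles shows that $\tr_N$ is a linear combination of the characters $u_g$. By Lemma~\ref{lem:frob}, no nonzero element is killed by all the $u_g$. Hence $A(N)$ is semisimple, and each of its characters is some $u_g$.

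We also need a relative form of this statement. Let $x'$ be a character of $A(N')$ that extends $u_g$, and let $e$ be its idempotent. Then $\tr_{N'}(e)\neq0$, so $E(e)$ is a nonzero multiple of the idempotent of $u_g$. By \eqref{eq:ext}, $x'=u_\gamma$ for some extension $\gamma$ of $g$.

Now suppose that $u_{g_0}=u_{g_1}=x$. The cylinder $N\times I$ arises from $N\sqcup N$ by attaching cells of dimension at most $q$. Let $N_1$ be a thin manifold realizing the cells of dimension less than $q$, and let $x_1$ be the pullback of $x$ under the projection $N_1\to N$. Applying the relative statement one handle at a time, we extend $g_0\sqcup g_1$ to a map $\gamma:N_1\to B$ with $u_\gamma=x_1$. The attaching map $\varphi$ of any remaining cell becomes null-homotopic in $N$. So $u_{\gamma\varphi}=\ep$, and $\gamma$ extends over that cell. Thus $g_0$ and $g_1$ are homotopic. Finally, evaluating \eqref{eq:ext2} on $e_{g'}$ gives \eqref{eq:weights}.
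\end{proof}

\subsection{Sectors and surgery}
Let $M$ be a $d$-manifold, possibly with boundary, and let $N$ be a skeleton. For $g\in\pi_0\Map(M,B)$, put
\[
Z(M,g)=Z(M;e_{g|N})\in V(\partial M).
\]

\begin{prop}\label{prop:sectors}
The vector $Z(M,g)$ does not depend on the skeleton. It has the following properties.
\begin{enumerate}
\item For every thin $N_1\to M$ and every $g_1\in\pi_0\Map(N_1,B)$, we have $Z(M;e_{g_1})=\sum_{g\mapsto g_1}Z(M,g)$. In particular $Z(M)=\sum_gZ(M,g)$.
\item Let $M'$ be obtained from $M$ by a surgery of index $k\leq q$, and let $g$ and $g'$ be the restrictions to $M$ and $M'$ of a $B$-structure on the trace. Then
\[
\frac{Z(M',g')}{m(g')}=b_k\,\frac{Z(M,g)}{m(g)}.
\]
\end{enumerate}
\end{prop}
\begin{proof}
(1) Suppose that $g_0:N\to B$ does not extend to $M$. Then there is a map $\varphi:S^{q-1}\to F(N)$, null-homotopic in $F(M)$, such that $g_0\varphi$ is essential. The product $e_{g_0}\cdot\varphi_*s_{q-1}$ is zero, and its insertion in $M$ is $c_{q-1}Z(M;e_{g_0})$. So $Z(M;e_{g_0})=0$. To get the formula, factor $N_1\to M$ through $N$ and expand the image of $e_{g_1}$ in minimal idempotents. Taking $N_1$ to be a second skeleton proves independence.

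(2) By Lemma~\ref{lem:embed}, we may write $M'$ as in \eqref{eq:surgery} with $N$ a skeleton. If $k\leq q-1$, then $N'$ is a skeleton of $M'$, and $Z(M',g')=Z(M;E(e_{g'|N'}))$. The claim follows from \eqref{eq:weights}. If $k=q$, then $N$ is a skeleton of $M'$, and $m(g')=m(g)$. By Lemma~\ref{lem:handle}(1),
\[
Z(M',g')=Z(M;\varphi_*s_{q-1}\cdot e_{g|N})=c_{q-1}Z(M,g).\qedhere
\]
\end{proof}

If $N$ is a skeleton of $Y\times I$, then insertion makes $V(Y)$ an $A(N)$-module. So the operators $Z(Y\times I,y)$ are complementary idempotents, and we obtain a decomposition
\[
V(Y)=\bigoplus_{y\in\pi_0\Map(Y,B)}V(Y)_y.
\]
The group $\Mod(Y)$ permutes these \emph{sectors} through its action on $\pi_0\Map(Y,B)$.

\section{Even dimensions}\label{sec:even}

\begin{Thm}\label{thm:even}
Let $Z$ be a simple TQFT of dimension $d=2q\geq4$. The following are equivalent.
\begin{enumerate}
\item $Z(S^q\times S^q)\neq0$.
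\item There are a finite background $B$, a homomorphism $\alpha:\Omega_d(B)\to\C^\times$ and $\lambda\in\C^\times$ such that, for every closed $M$,
\[
Z(M)=\lambda^{\chi(M)}\sum_{g\in\pi_0\Map(M,B)}m(g)\,\alpha(M,g).
\]
\end{enumerate}
When they hold, every sector $V(Y)_y$ has dimension at most one. When they fail, $Z$ vanishes on every manifold of the form $M\#(S^q\times S^q)$.
\end{Thm}
\begin{proof}
Assume (1). Take $B$ from Section~\ref{sec:decomp}, and choose $\lambda$ with $\lambda^2=b_0$. For closed $M$, set
\[
\alpha(M,g)=\lambda^{-\chi(M)}Z(M,g)/m(g).
\]
A surgery of index $k$ changes $\chi$ by $2(-1)^k$. So by Proposition~\ref{prop:sectors}(2), $\alpha$ is invariant under $B$-surgeries of index at most $q$. Since $d=2q$, every other surgery is the inverse of one of these. Hence $\alpha$ is a bordism invariant. It is multiplicative under disjoint union and equals $1$ on the empty manifold, so it is a homomorphism to $\C^\times$. Proposition~\ref{prop:sectors}(1) now gives (2).

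Let $f\in\Mod(Y)$ fix $y$. The fiber of $\Map(M_f,B)\to\Map(Y,B)$ over $y$ is a space of paths from $y$ to $y\circ f$. Its components form a torsor $\Pi(f,y)$ under $\pi_1(\Map(Y,B),y)$. Since $\chi(M_f)=0$, Proposition~\ref{prop:sectors}(1) and \eqref{eq:fibration} give
\begin{equation}\label{eq:trace}
\Tr\bigl(Z(f)\mid V(Y)_y\bigr)=\frac1{|\Pi(f,y)|}\sum_{\gamma\in\Pi(f,y)}\alpha(M_f,\gamma).
\end{equation}
For $f=\mathrm{id}$ the manifold $M_f$ is an oriented boundary, so by \eqref{eq:bordism} all the terms are roots of unity. Hence $\dim V(Y)_y\leq1$.

Assume (2). The manifold $S^q\times S^q$ is stably parallelizable, so it has a $B$-structure. Every such structure extends over $S^q\times D^{q+1}$, because $\pi_iF=0$ for $i\geq q$. The sum in (2) is therefore positive, which gives (1). The last assertion follows from $Z(M\#(S^q\times S^q))=c_{q-1}Z(M)$.
\end{proof}

\begin{Cor}\label{cor:four}
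Let $Z$ be a simple four-dimensional TQFT that is nonzero on $S^2\times S^2$ and on $\mathbb{CP}^2$. There are a finite group $G$, a class $\omega\in H^4(G;\C^\times)$ and $\lambda,\mu\in\C^\times$ such that, for every closed connected $M$,
\[
Z(M)=\frac{\lambda^{\chi(M)}\mu^{\sigma(M)}}{|G|}\sum_{\phi:\pi_1M\to G}\langle\omega,\phi_*[M]\rangle.
\]
\end{Cor}
\begin{proof}
Here $F\simeq BG$ for a finite group $G$. As $BSO$ is simply connected, the fibration $B\to BSO$ is classified by an element of $H^2(BSO;Z(G))$. This element pulls back to zero on $\mathbb{CP}^2$, since $\mathbb{CP}^2$ has a $B$-structure. The pullback is injective because $w_2(\mathbb{CP}^2)\neq0$. So $B\simeq BSO\times BG$, and $\Omega_4(B)\cong\mathbb Z\oplus H_4(G;\mathbb Z)$, where the first coordinate is the signature.
\end{proof}

If instead $Z(S^2\times S^2)\neq0$ and $Z(\mathbb{CP}^2)=0$, the classifying element is given by a central involution $z\in G$. The sum then runs over spin structures twisted by $G/\langle z\rangle$, which is the case of emergent fermions in \cite{LW,Re}.

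\begin{exmp}
Higman's group is infinite, has no nontrivial finite quotient, and has a presentation with four generators and four relations \cite{Hig}. Let $W$ be a regular neighborhood of the presentation complex in $\mathbb R^5$, and let $M=\partial W$. Then $\chi(M)=2$, every $B$-structure on $M$ extends over $W$, and $\Map(M,B)\simeq BG$. Hence $Z(M)=\lambda^2/|G|=Z(S^4)$. So no unitary TQFT distinguishes $M$ from $S^4$, although $\pi_1M$ is infinite.
\end{exmp}

\section{Middle-dimensional surgery in odd dimensions}\label{sec:odd}

In this section $d=2q+1$ with $q\geq2$, and $Z$ is simple and unitary. Fix a closed connected $2q$-manifold $Y$. By the constructions of Lemma~\ref{lem:embed}, there are a $(2q-1)$-dimensional handlebody $L_1$, with handles of index at most $q-1$, and a $(q-1)$-connected embedding $L_1\times I\subset Y$. Put
\[
Q_n=\bigl(L_1\,\natural\,n(S^q\times D^{q-1})\bigr)\times I,\qquad N_n=Q_n\times I,\qquad A_n=V(\partial N_n).
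\]
Thus $N_0$ is a skeleton of $Y\times I$, and $N_n=N_0\natural nT_q$. Fix a minimal idempotent $e_0$ of $A_0=A(N_0)$.

Stacking in the last coordinate makes $A_n$ an algebra. It is commutative because $N_n$ has two interval factors. For every embedding of $Q_n$ in a closed $2q$-manifold $Y_1$, the algebra acts on $V(Y_1)$ by insertion in $Y_1\times I$, and reflection of $I$ gives the adjoint operator. For $Q_n\times\{1\}\subset\partial N_n$ this action is multiplication on $A_n$. So $A_n$ is a commutative $C^*$-algebra.

The inclusions obtained by omitting some summands $T_q$ induce injective $*$-homomorphisms, which are given by attaching $q$-handles. We write $\iota:A_r\to A_{r+1}$ for the standard one. We write $\iota_1,\dots,\iota_n:A_{r+1}\to A_{r+n}$ for those that keep the first $r$ summands and one of the last $n$.

The next lemma is the gauge-fixing step. The first $r$ spheres serve as a reference for the others.

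\begin{lem}\label{lem:gauge}
There are $r\geq0$ and a minimal idempotent $e\leq e_0$ in $A_r$ such that the algebras $\cA_n=eA_{r+n}$ have the following property: the map $a\otimes b\mapsto\iota_1(a)\iota_2(b)$ is an isomorphism $\cA_1\otimes\cA_1\to\cA_2$.
\end{lem}
\begin{proof}
Take any $r$ and any minimal $e\leq e_0$. Disjoint handles can be attached and removed in either order, so $\iota_1^\dagger\iota_2=\iota\iota^\dagger$. The map $\iota^\dagger$ sends $\cA_1$ to $\C e$. It follows that
\[
\langle\iota_1(a)\iota_2(b),\iota_1(a')\iota_2(b')\rangle=\|e\|^{-2}\langle a,a'\rangle\langle b,b'\rangle
\]
for $a,b,a',b'\in\cA_1$. So the map is injective, and $\dim\cA_2\geq(\dim\cA_1)^2$.

Suppose that this inequality is strict for all $r$ and $e$. Put $a_r=\dim e_0A_r$. Summing over the $a_r$ choices of $e$ and applying the Cauchy--Schwarz inequality gives $a_{r+2}\geq a_r+a_{r+1}^2/a_r$. The ratios $\rho_r=a_{r+1}/a_r$ then satisfy $\rho_{r+1}\geq\rho_r+\rho_r^{-1}$, so they tend to infinity. This contradicts Lemma~\ref{lem:growth}.
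\end{proof}

Fix such $r$ and $e$. Call the last $n$ core spheres of $N_{r+n}$ \emph{free}. Embedding the free sphere of $N_{r+1}$ trivially in a disc gives a character $\ep:\cA_1\to eA_r=\C$.

A \emph{clasp} is an embedding of $N_{r+n}$ in itself that is obtained from the standard one by a crossing change between two different free spheres, performed along an arc in the collar. Equivalently, either one of the two spheres is replaced by its connected sum with a meridian of the other. A clasp can be undone by another clasp.

\begin{lem}\label{lem:group}
The algebra $\cA_1$ has a basis $H$ that is a finite abelian group under multiplication, with $\ep(h)=1$ for all $h\in H$. A clasp between the $i$-th and $j$-th free spheres multiplies $\iota_1(h_1)\cdots\iota_n(h_n)$ by $\beta(h_i,h_j)$, where $\beta$ is a bicharacter of $H$ that depends on the clasp.
\end{lem}
\begin{proof}
We have $\partial N_{r+n}=\partial N_r\#n(S^q\times S^q)$. In each new summand, the first factor is parallel to a free sphere and the second factor is its belt sphere. Let $\sigma_i$ be an orientation-preserving diffeomorphism, supported in the $i$-th summand and away from $Q_r$, that exchanges the two factors. It acts on $\cA_n$. The product $\sigma_1\cdots\sigma_n$ carries $Q_{r+n}$ to the submanifold $Q'_{r+n}$ formed from $Q_r$ and neighborhoods of the belt spheres. So it conjugates the multiplication operators on $\cA_n$ to the algebra $\mathcal B_n$ of insertions along $Q'_{r+n}$. In particular, $\mathcal B_n$ is a maximal abelian $*$-algebra of operators on $\cA_n$. By Lemma~\ref{lem:gauge}, $\mathcal B_2$ is generated by its two copies of $\mathcal B_1$.

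Let $H$ be a basis of $\cA_1$ consisting of eigenvectors of $\mathcal B_1$. The $i$-th copy of $\mathcal B_1$ commutes with multiplication by $\iota_j(\cA_1)$ for $j\neq i$, as one sees by conjugating with $\sigma_i$. It also intertwines $\iota_i$ with the action on $\cA_1$, since the other handles are attached away from its support. So each $\iota_1(h)\iota_2(k)$ with $h,k\in H$ is an eigenvector of $\mathcal B_2$.

Consider a clasp of $N_{r+2}$. The map $\pi_1Q'_{r+2}\to\pi_1\partial N_{r+2}$ is onto, and homotopic arcs are isotopic in these dimensions. So we may assume that the arc of the clasp lies in $Q'_{r+2}\times I$. The complement of the clasp then differs from the collar only inside $Q'_{r+2}\times I$. Hence the clasp acts as an element of $\mathcal B_2$, and it multiplies $\iota_1(h)\iota_2(k)$ by a scalar $\beta(h,k)$. This scalar is nonzero because the clasp can be undone. For general $n$, the arc can be chosen away from the other free spheres, and the same scalar occurs.

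Inserting a product $hh'$ on a sphere is the same as inserting $h$ and $h'$ on two parallel copies of it. A clasp with this pair consists of one clasp with each copy, along parallel arcs. Therefore
\begin{equation}\label{eq:mult}
\beta(h'',k)=\beta(h,k)\beta(h',k)\quad\text{whenever $h''$ occurs in $hh'$}.
\end{equation}
The same holds in the second variable.

A belt sphere is obtained from a trivially embedded sphere by one clasp with the core. Call its scalar $\beta_0$. Inserting $k$ on the belt sphere thus multiplies $h$ by $\ep(k)\beta_0(h,k)$. These insertions form a basis of $\mathcal B_1$, so the matrix $\bigl(\ep(k)\beta_0(h,k)\bigr)$ is invertible. In particular $\ep(k)\neq0$, and we rescale $H$ so that $\ep(k)=1$. The functions $\beta_0(h,\cdot)$ are pairwise distinct. By \eqref{eq:mult}, at most one basis element occurs in $hh'$, and applying $\ep$ shows that $hh'\in H$. The functions $\beta_0(h,\cdot)$ vanish nowhere, so the finite commutative semigroup $H$ has cancellation and is a group. Finally, \eqref{eq:mult} says that every $\beta$ is a bicharacter.
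\end{proof}

For a framed link $K$ of $q$-spheres in $Y\times I$ that is disjoint from $N_0$, let $(Y\times I)_K$ be the bordism obtained by surgery on $K$.

\begin{prop}\label{prop:middle}
Up to multiplication by positive real numbers, there are only finitely many operators $Z((Y\times I)_K;e_0)$ on $V(Y)$.
\end{prop}
\begin{proof}
Let $C:Y\to Y^+=Y\#r(S^q\times S^q)$ be given by $r$ trivial $q$-handles, attached in a disc next to $Q_0$. Their cores determine an embedding $Q_r\subset Y^+$. By general position we may assume that $K$ misses the product of $I$ with $Q_0$ and with this disc. Then $K$ is also a link in $(Y^+\setminus Q_r)\times I$. By \eqref{eq:surgery}, the operator
\[
Z(C^\rev)\,Z((Y^+\times I)_K;e)\,Z(C)
\]
is the insertion in $(Y\times I)_K$ of the image of $e$ under the adjoint of $A_0\to A_r$. That image is $\|e\|^2\|e_0\|^{-2}e_0$. It therefore suffices to treat the operators $Z((Y^+\times I)_K;e)$, which act on $U=eV(Y^+)$. We may assume that $U\neq0$.

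Let $K$ be any framed link in $(Y^+\setminus Q_r)\times I$, with $n$ components. Join each component to $N_r$ by a framed arc. This gives an embedding of $N_{r+n}$ in $Y^+\times I$. For $h\in H^n$, let $O_K(h)$ be the operator on $U$ obtained by inserting $\iota_1(h_1)\cdots\iota_n(h_n)$. Then $O_K(1)$ is the identity, and composition of these operators corresponds to stacking of links.

Move one link through another in the $I$ direction. In a generic such motion the arcs meet nothing, since $q\geq2$, and the spheres cross finitely many times. Each crossing change is a clasp. Indeed $\pi_1N_0\to\pi_1Y^+$ is onto and the spheres have codimension at least three, so the arc of a crossing can be isotoped into the collar of the embedded handlebody. Put $\ell=|H|$, and let $\mu_\ell$ be the group of $\ell$-th roots of unity. Lemma~\ref{lem:group} shows that any two operators $O_K(h)$ and $O_{K'}(h')$ commute up to an element of $\mu_\ell$. In the same way we can move a stacked copy of $K$ to a parallel copy, and we find
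\begin{equation}\label{eq:proj}
O_K(h)O_K(h')=\kappa(h,h')\,O_K(hh')
\end{equation}
for a bicharacter $\kappa$ of $H^n$. Hence $\mu_\ell$ and all the operators $O_K(h)$ generate a subgroup $\cP\subset GL(U)$ of exponent dividing $\ell^2$. By Burnside's theorem on linear groups of finite exponent, $\cP$ is finite. Let $\mu_M$ be its subgroup of scalars.

Surgery on a free sphere is the insertion of the image $s\in\cA_1$ of $s_q$. As in \eqref{eq:s}, we have $as=\ep(a)s$ for $a\in\cA_1$, and $\ep(s)=c_q>0$. Hence $s=(c_q/\ell)\sum_{h\in H}h$, and
\[
Z((Y^+\times I)_K;e)=(c_q/\ell)^n\sum_{h\in H^n}O_K(h).
\]

Let $H_0\subset H^n$ be the subgroup on which $O_K$ is scalar. Its index is at most $|\cP|$. By \eqref{eq:proj}, the sum over a coset $hH_0$ is
\[
O_K(h)\sum_{z\in H_0}\kappa(h,z)^{-1}O_K(z).
\]
The last factor is the Gauss sum of a quadratic function $H_0\to\mu_M$. The bilinear form of this function is the restriction of $\kappa^{-1}$, and so does not depend on $h$. Let $H_1$ be the radical of that form. Completing the square and applying Milgram's formula \cite[App.~4]{MH}, we see that the Gauss sum either vanishes or lies in $\sqrt{|H_0||H_1|}\,\mu_{8M}$. So the whole operator is a positive multiple of a sum of at most $|\cP|$ elements of the finite set $\mu_{8M}\cP$.
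\end{proof}

\section{Generalized property F}\label{sec:F}

We use two standard facts about manifolds with $B$-structure. First, a manifold of dimension $2k$ can be made $k$-connected over $B$ by surgeries of index at most $k$ in its interior \cite[Thm.~1.2]{W1}; see also \cite{Kr}. Second, let $W$ be a bordism of dimension $n$ that is a product along its sides. If the inclusion of its incoming end is $k$-connected and $k\leq n-4$, then $W$ can be built on that end without handles of index at most $k$ \cite{W2}.

\begin{Thm}\label{thm:main}
Let $Z$ be a simple TQFT of dimension $d\geq4$. Assume either that $Z$ is unitary, or that $d=2q$ and $Z(S^q\times S^q)\neq0$. Then for every closed $(d-1)$-manifold $Y$, the image of $\Mod(Y)$ in $PGL(V(Y))$ is finite.

If $d=4$ or if $4$ does not divide $d$, then the image in $GL(V(Y))$ is finite. In these dimensions the same conclusion holds for every unitary TQFT.
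\end{Thm}
\begin{proof}
Under either assumption \eqref{eq:hyp} holds, so Section~\ref{sec:decomp} applies. There are finitely many sectors, and we may replace $\Mod(Y)$ by the finite-index subgroup that preserves each of them.

\emph{Even dimensions.} By Theorem~\ref{thm:even}, this subgroup acts on each nonzero sector through a character $\chi_y$, which is given by \eqref{eq:trace}. By \eqref{eq:bordism}, the values of $\alpha$ on two $B$-structures of one manifold differ by a root of unity of bounded order. So for $\gamma\in\Pi(f,y)$, the quotient $\chi_y(f)/\alpha(M_f,\gamma)$ lies in a finite set that does not depend on $f$. It follows that each character $\chi_y/\chi_{y'}$ takes finitely many values. Hence the projective image is finite.

If $d\equiv2\pmod4$, then $\Omega_d(B)$ is finite. If $d=4$, then $M_f$ has signature zero, so its class lies in the finite kernel in \eqref{eq:bordism}. In both cases $\alpha(M_f,\gamma)$ takes finitely many values, and so does $\chi_y$.

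\emph{Odd dimensions.} Now $Z$ is unitary, so all the constants $b_k$ are positive. Call a surgery \emph{non-middle} if its index is not $q+1$. Such a surgery, or its inverse, has index at most $q$. By Proposition~\ref{prop:sectors}(2), a non-middle $B$-surgery multiplies $Z(M,g)$ by a positive number.

Fix a $B$-structure $y$ on $Y$. Consider the group of pairs consisting of a diffeomorphism $f$ and a homotopy from $y\circ f$ to $y$, taken up to isotopy. Each pair gives a $B$-structure on the mapping cylinder $C_f$. Up to $B$-bordism relative to the boundary, the bordisms from $(Y,y)$ to itself form a group isomorphic to $\Omega_d(B)$, which is finite because $d$ is odd. So for all $f$ in a subgroup $\Gamma\subset\Mod(Y)$ of finite index, $C_f$ has a $B$-structure that is bordant to the one on $Y\times I$. It suffices to show that $\Gamma$ has finite image on $V(Y)_y$.

Choose a $B$-bordism $C:Y\to Y'$, made of handles of index at most $q$, such that $Y'\to B$ is $q$-connected. For $f\in\Gamma$, put
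\[
M=C\circ C_f\circ C^\rev:Y'\to Y',
\]
and let $g$ be the induced $B$-structure on $M$. The bordism $C^\rev\circ M\circ C$ is obtained from $C_f$ by non-middle $B$-surgeries. It is also obtained from $M$ by attaching handles of index at least $q+1$, so a skeleton of $M$ is a skeleton of it. Therefore
\begin{equation}\label{eq:reduce}
Z(f)\,Z(Y\times I,y)\in\mathbb R_{>0}\cdot Z(C^\rev)\,Z(M,g)\,Z(C).
\end{equation}

By the choice of $\Gamma$, there is a $B$-bordism $W$ from $Y'\times I$ to $M$, relative to the boundary. It has dimension $2q+2$, so we may assume that $W\to B$ is $(q+1)$-connected. Then $Y'\times I\to W$ is $q$-connected. Since $q\leq(2q+2)-4$, we can build $W$ from $(q+1)$-handles followed by handles of higher index. The $(q+1)$-handles perform surgery on a framed link $K\subset Y'\times I$, and the remaining handles perform non-middle surgeries.

Apply Section~\ref{sec:odd} to $Y'$, with $e_0$ the idempotent of its $B$-structure. After moving $K$ off $N_0$, we see that $N_0$ is a skeleton of $(Y'\times I)_K$. So $Z(M,g)$ is a positive multiple of $Z((Y'\times I)_K;e_0)$. By Proposition~\ref{prop:middle} and \eqref{eq:reduce}, the restrictions of the operators $Z(f)$ to $V(Y)_y$ lie on finitely many positive rays. These restrictions are unitary, so there are finitely many of them.

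Finally, write an arbitrary unitary theory as a direct sum of simple ones. For connected $Y$, its representation is the direct sum of theirs. For general $Y$, the finite-index subgroup that preserves every component acts by a tensor product of such direct sums. So finiteness of the linear image passes to all unitary theories.
\end{proof}

\begin{rem}
The condition $d\geq4$ is sharp by \cite{Fu}. For $q=1$ the algebras $A_n$ of Section~\ref{sec:odd} are no longer commutative, and the arcs joining link components can be knotted and linked.

Labeled defects can be handled as in \cite[Lem.~2.4]{LR1}. Suppose that $Z$ also assigns spaces $V(Y;a)$ to $(d-1)$-manifolds with labeled boundary, and that the state space of the double of $Y$ decomposes equivariantly as $\bigoplus_aV(Y;a)\otimes V(Y;a)^*$. Extending diffeomorphisms by the identity on the second half and applying Theorem~\ref{thm:main}, we see that $\Mod(Y,\partial Y)$ has finite projective image on every $V(Y;a)$. For $d=4$ this applies to link complements in the $3$-sphere.
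\end{rem}

\end{document}
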